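\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\Fb}{\overline{\mathcal F}}
\newcommand{\Wq}{W^{\rm qc}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\cav}{\mathcal C}
\newcommand{\dH}{\,d\mathcal H^{n-1}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\title{The relaxed Jacobian and the relaxed energy of cavitating maps in the weak $W^{1,p}$-convergence}
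\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n\geq3$ and $n-1<p<n$, we compute the relaxed total variation of the Jacobian of an arbitrary map in $W^{1,p}(\Om;\R^n)$, and show that weak and strong approximations give the same value. We deduce the integral representation, singular part included, of Marcellini's relaxed energy for all polyconvex integrands growing like $|\xi|^p+|\det\xi|$. For quasiconvex integrands the same formula holds on maps with simple cavities, and we prove that it is false in general.
\end{abstract}

\noindent {\bf AMS (MOS) 2020 subject classification:} 49J45, 74B20, 46E35, 55M25.

\section{Introduction}\label{sec:intro}
Let $n\geq3$, let $\Om\subset\R^n$ be a bounded open set with Lipschitz boundary, and let $W:\R^{n\times n}\to[0,+\infty)$ be continuous. The elastic energy of a smooth deformation $v:\overline\Om\to\R^n$ is
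\begin{equation}\label{energy}
\F(v;\Om):=\int_\Om W(\nabla v)\,dx.
\end{equation}
Throughout the paper $p\in(n-1,n)$, and we are interested in the growth conditions
\begin{equation}\label{growth}
c\,(|\xi|^p+|\det\xi|)-C\leq W(\xi)\leq C\,(1+|\xi|^p+|\det\xi|),\qquad c,C>0.
\end{equation}
This is the regime of cavitation \cite{Ba}: the map $x/|x|$, which opens a hole at the origin, belongs to $W^{1,p}$. The integral \eqref{energy} does not see the volume of the hole, and in general it is not weakly lower semicontinuous in $W^{1,p}$ \cite{BM}. For this reason Marcellini \cite{Ma1} proposed to define the energy of $u\in W^{1,p}(\Om;\R^n)$ as\footnote{Approximating maps of class $C^1$ or $W^{1,n}_{\rm loc}$ give the same functional, see Remark \ref{rem:class}.}
\begin{equation}\label{relaxed}
\Fb(u;\Om):=\inf\Big\{\liminf_{k\to+\infty}\F(v_k;\Om):\ (v_k)\subset C^\infty(\overline\Om;\R^n),\ v_k\wto u\text{ in }W^{1,p}\Big\}.
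\end{equation}
For radial deformations he found that $\Fb$ contains an extra term, proportional to the volume of the cavity \cite{Ma2}; see also \cite{CP}.

The problem we address is to compute $\Fb(u;\Om)$ for a general $u$. Fonseca and Mal\'y \cite{FM} proved that the relaxed energy, when finite, is represented by a measure. Bouchitt\'e, Fonseca and Mal\'y \cite{BFM} proved that its absolutely continuous part has density $\Wq(\nabla u)$, where $\Wq$ is the quasiconvex envelope of $W$. These results identify neither the singular part nor the maps of finite energy; we refer to \cite{GK} for a recent account of the theory.

The difficulty is already present for $W(\xi)=|\det\xi|$. In this case \eqref{relaxed} is the relaxed total variation of the Jacobian, denoted by $TV(u;\Om)$. We write $TV^s(u;\Om)$ for its variant in which $v_k\to u$ strongly in $W^{1,p}$. Formulas for $TV$ were obtained for maps with a point singularity in \cite{FFM1,FFM2,Pa,Mu}, and in \cite{FFM2} they are used to relax certain polyconvex energies at maps which are locally Lipschitz outside one point. De Philippis \cite{DP} found further classes of maps for which $TV$ equals the total variation of the distributional determinant $\Det\nabla u$, and computed on them the relaxation of some polyconvex functionals. Related formulas in the strict $BV$-convergence, again for special classes of maps, are in \cite{MuS}. To our knowledge no formula was available for a general $u$, and it was not known whether $TV=TV^s$, or whether these functionals depend on $p$.

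To state our results, for $y\in\R^n$ we set, following Jerrard and Soner \cite{JS},
\begin{equation}\label{def_J}
u_y:=\frac{u-y}{|u-y|},\qquad J_u^y:=\frac1{\omega_n}\Det\nabla u_y,
\end{equation}
where $\omega_n$ is the volume of the unit ball. For almost every $y$ this is a distribution in $\Om$. It counts, with sign, the points at which $u$ takes the value $y$ or opens a cavity containing $y$. After the preliminaries of Section \ref{sec:prel}, we prove in Section \ref{sec:TV} the following formula.

\begin{Theorem}\label{thm:TV}
For every $u\in W^{1,p}(\Om;\R^n)$,
\begin{equation}\label{TV_formula}
TV(u;\Om)=TV^s(u;\Om)=\int_{\R^n}|J_u^y|(\Om)\,dy.
\end{equation}
If this quantity is finite, the measures $\mu_u^\pm:=\int_{\R^n}(J_u^y)^\pm\,dy$ satisfy
\begin{equation}\label{decomposition}
\mu_u^\pm=(\det\nabla u)^\pm\,\mathcal L^n+\sigma_u^\pm,\qquad \sigma_u^\pm\perp\mathcal L^n.
\end{equation}
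\end{Theorem}

In particular $TV$ does not depend on $p$. No assumption is made on the singular set of $u$, and $\sigma_u^\pm$ may have a Cantor part. In Section \ref{sec:poly} we show that these two measures give the singular part of the relaxed energy.

\begin{Theorem}\label{thm:poly}
Let $W$ satisfy \eqref{growth}. There are constants $\ell_+,\ell_->0$ such that
\begin{equation}\label{recession}
\lim_{t\to+\infty}t^{-n}\Wq(t\xi)=\ell_+(\det\xi)^++\ell_-(\det\xi)^-\qquad\forall\xi\in\R^{n\times n}.
\end{equation}
A map $u\in W^{1,p}(\Om;\R^n)$ has $\Fb(u;\Om)<+\infty$ if and only if \eqref{TV_formula} is finite. For every such $u$,
\begin{equation}\label{representation}
\Fb(u;\Om)=\int_\Om\Wq(\nabla u)\,dx+\ell_+\sigma_u^+(\Om)+\ell_-\sigma_u^-(\Om),
\end{equation}
provided that $W=P+f$, with $P\geq0$ polyconvex and $0\leq f(\xi)\leq C(1+|\xi|^p)$. The inequality $\leq$ in \eqref{representation} holds without this last assumption.
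\end{Theorem}

In Section \ref{sec:simple} we remove the assumption on $W$ for the deformations usually considered in cavitation theory (see Remark \ref{rem:MS}). We say that $u$ has \emph{simple cavities} if \eqref{TV_formula} is finite, $\sigma_u^-=0$, $\sigma_u^+$ is purely atomic, and for each atom $x$ the function $y\mapsto J_u^y(\{x\})$ is a.e. equal to the characteristic function of a set $\cav_x$. This set is the cavity opened at $x$, and $\sigma_u^+(\{x\})=|\cav_x|$.

\begin{Theorem}\label{thm:simple}
Let $W$ be any continuous integrand satisfying \eqref{growth}, and let $u\in W^{1,p}(\Om;\R^n)$ have simple cavities. Then
$$
\Fb(u;\Om)=\int_\Om\Wq(\nabla u)\,dx+\ell_+\sum_x|\cav_x|.
$$
\end{Theorem}

Thus the cost of a simple cavity depends on its volume and not on its shape. For integrands of linear growth, the singular part of the relaxation in $BV$ is always determined by the recession function of $\Wq$ \cite{AD,FMu}, so one might expect \eqref{representation} to hold without any restriction. In Section \ref{sec:example} we show that it does not.

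\begin{Theorem}\label{thm:example}
Let $n=3$, $2<p<3$ and $\Om=(-1,1)^3$. There are a quasiconvex $W$ satisfying \eqref{growth} and a $0$-homogeneous map $u$, locally Lipschitz outside the origin, such that
$$
\Fb(u;\Om)<\int_\Om W(\nabla u)\,dx+\ell_+\sigma_u^+(\Om)+\ell_-\sigma_u^-(\Om)<+\infty.
$$
\end{Theorem}

Several tools come from earlier work. The lower bound in Theorem \ref{thm:TV} is a coarea argument of the kind used in \cite{JS,DL,DP}. The upper bound combines Bethuel's method of good and bad cubes \cite{Be} with White's theorem on least-area mappings \cite{Wh}. In Section \ref{sec:simple} we select a surface on which a subsequence converges uniformly, and interpolate in a shell at a small cost in Jacobian; for this technique see \cite{FFM1} and \cite[Proposition 3.3]{BCS}.

We end with the limits of our results. The integrand is finite, so the constraint $\det\nabla v>0$ is not treated. For a general quasiconvex $W$ and a map whose cavities are not simple, we determine whether $\Fb$ is finite and bound it from above, but we do not compute it. Finally, $n\geq3$ is necessary: in the plane there are maps with $J_u^y=0$ for a.e. $y$ and $TV>0$ \cite{FFM1,Pa}.

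\section{Preliminaries}\label{sec:prel}
Cubes are open and have sides parallel to the axes, and $Q_h(x)$ is the cube of centre $x$ and side $h$. A \emph{shell} is a set $\overline{Q'}\setminus Q$, where $Q,Q'$ are cubes with $\overline Q\subset Q'$. We write $\chi_A$ for the characteristic function of $A$, and $\nabla_\tau$ for the tangential gradient. The constant $C$ may change from line to line; unless otherwise stated it depends only on $n$, $p$ and the integrand.

\subsection{Quasiconvex envelopes}
For a continuous $g:\R^{m\times m}\to\R$ set
$$
g^{\rm qc}(\xi):=\inf\Big\{\int_{(0,1)^m}g(\xi+\nabla\phi)\,dx:\ \phi\in W_0^{1,\infty}((0,1)^m;\R^m)\Big\}.
$$
Either $g^{\rm qc}\equiv-\infty$, or $g^{\rm qc}$ is finite and is the largest quasiconvex function below $g$. In the second case it is continuous, and convex along rank-one lines; see \cite{Da} and \cite[Appendix]{KP}. Since the left-hand side of \eqref{growth} is polyconvex, $\Wq$ satisfies \eqref{growth} whenever $W$ does. Moreover \cite[Chapter 9]{Da}, for every $v\in C^\infty(\overline\Om;\R^n)$ there are Lipschitz maps $w_j\to v$ uniformly with
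\begin{equation}\label{Dacorogna}
\limsup_{j\to+\infty}\int_\Om W(\nabla w_j)\,dx\leq\int_\Om\Wq(\nabla v)\,dx.
\end{equation}

\begin{Theorem}[\textbf{Fonseca--Mal\'y}]\label{thm:FM}
Let $V:\R^{n\times n}\to\R$ be quasiconvex with $0\leq V(\xi)\leq C(1+|\xi|^n)$, and let $B$ be a ball. If $(v_k)\subset W^{1,n}(B;\R^n)$ converges weakly in $W^{1,p}$ to $u\in W^{1,p}(B;\R^n)$, with $p>n-1$, then $\int_BV(\nabla u)\,dx\leq\liminf_k\int_BV(\nabla v_k)\,dx$.
\end{Theorem}
\begin{proof}
See \cite{FM}.
\end{proof}

\begin{Remark}[\textbf{The approximating class}]\label{rem:class}
The flow of a smooth vector field pointing strictly into $\Om$ gives diffeomorphisms $\Phi_j$ of $\R^n$, converging to the identity in $C^1$, with $\Phi_j(\overline\Om)\subset\Om$. For $v\in W^{1,p}(\Om;\R^n)$ we have $v\circ\Phi_j\to v$ in $W^{1,p}$, and the Jacobians converge in $L^1$ if $\det\nabla v\in L^1$. If in addition $v\in W^{1,n}_{\rm loc}$, then $v\circ\Phi_j$ is approximated in $W^{1,n}(\Om;\R^n)$ by its mollifications. Hence $\Fb$, $TV$ and $TV^s$ do not change if the maps $v_k$ are only required to be in $W^{1,n}_{\rm loc}\cap W^{1,p}$. In particular we may use Lipschitz maps.
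\end{Remark}

\subsection{Degree of boundary data}
Let $D$ be a closed cube or a shell, and let $\varphi:\partial D\to\R^n$ be continuous. For $y\notin\varphi(\partial D)$ we denote by $\deg\varphi(y)$ the Brouwer degree at $y$ of any continuous extension of $\varphi$ to $D$. If $w$ is a Lipschitz extension, the area formula gives
\begin{equation}\label{area}
\|\deg\varphi\|_{L^1}\leq\int_D|\det\nabla w|\,dx,\qquad
\int_{\R^n}b\,\deg\varphi\,dy=\int_Db(w)\det\nabla w\,dx
\end{equation}
for every bounded Borel function $b$.

If a cube $Q$ contains the origin, each $x\neq0$ is uniquely written as $t\theta$ with $t>0$ and $\theta\in\partial Q$. The \emph{interpolation} between two Lipschitz maps $\varphi,\psi:\partial Q\to\R^n$ is $H(t\theta):=(2-t)\varphi(\theta)+(t-1)\psi(\theta)$, $1\leq t\leq2$. Computing in the coordinates $(t,\theta)$ we find
\begin{equation}\label{interpolation}
\int_{2Q\setminus Q}|\det\nabla H|\,dx\leq\int_{\partial Q}|\varphi-\psi|\,(|\nabla_\tau\varphi|+|\nabla_\tau\psi|)^{n-1}\dH.
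\end{equation}
Since $p>n-1$, the space $W^{1,p}(\partial Q)$ embeds compactly in $C^0(\partial Q)$.

\begin{Lemma}[\textbf{Continuity of the degree}]\label{lem:degree}
Let $Q$ be a cube of side $h$ and $\varphi,\psi\in W^{1,p}(\partial Q;\R^n)$. Then $|\varphi(\partial Q)|=0$, and $\|\deg\varphi-\deg\psi\|_{L^1}$ is at most the right-hand side of \eqref{interpolation}. If $A\in\R^{n\times n}$ and $e\geq0$ satisfy
\begin{equation}\label{excess}
\int_{\partial Q}|\nabla_\tau(\varphi(x)-Ax)|^p\dH\leq h^{n-1}e^p,
\end{equation}
then
\begin{equation}\label{almost_affine}
\Big|\int_{\R^n}(\deg\varphi)^\pm\,dy-h^n(\det A)^\pm\Big|\leq Ch^ne\,(|A|+e)^{n-1}.
\end{equation}
\end{Lemma}
\begin{proof}
Divide $\partial Q$ into $(n-1)$-dimensional cubes $F_i$ of side $\rho$. By Morrey's inequality and $p<n$,
$$
\sum_i({\rm diam}\,\varphi(F_i))^n\leq C\rho^{\,n(1-\frac{n-1}p)}\|\nabla_\tau\varphi\|_{L^p}^n,
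$$
and letting $\rho\to0$ we get $|\varphi(\partial Q)|=0$. For Lipschitz $\varphi,\psi$, the degree of $H$ on the boundary of the shell is $\deg\psi-\deg\varphi$, so the $L^1$ estimate follows from \eqref{area} and \eqref{interpolation}. In general we approximate $\varphi,\psi$ in $W^{1,p}$ by Lipschitz maps. The degrees converge outside $\varphi(\partial Q)\cup\psi(\partial Q)$, and Fatou's lemma applies.

Finally, let $L$ be the affine map with gradient $A$ which agrees with $\varphi$ at a fixed point of $\partial Q$. By \eqref{excess} and Morrey's inequality,
\begin{equation}\label{Morrey}
|\varphi-L|\leq Che\qquad\text{on }\partial Q.
\end{equation}
Taking $\psi=L$ and using H\"older's inequality we obtain \eqref{almost_affine}.
\end{proof}

The next lemma is the equidimensional case of the theorem of White \cite{Wh}. We include a proof, which is the only place where $n\geq3$ is essential.

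\begin{Lemma}[\textbf{Optimal filling}]\label{lem:filling}
Let $D$ be a closed cube or a shell, let $\varphi:\partial D\to\R^n$ be Lipschitz, and let $\eta>0$. Then $\varphi$ has a Lipschitz extension $w:D\to\R^n$ such that
$$
\int_D(\det\nabla w)^\pm\,dx\leq\int_{\R^n}(\deg\varphi)^\pm\,dy+\eta.
$$
\end{Lemma}
\begin{proof}
By the second formula in \eqref{area} with $b=1$, it suffices to obtain $\int_D|\det\nabla w|\,dx\leq\|\deg\varphi\|_{L^1}+\eta$.

We first project onto a grid, as in \cite{FF}. For $\delta>0$ and $a\in[0,\delta)^n$ set $\Lambda:=a+\delta\Z^n$ and $X:=\bigcup_{z\in\Lambda}\partial Q_\delta(z)$. Let $\Pi:\R^n\setminus\Lambda\to X$ be the radial projection from the centre in each cube. Its local Lipschitz constant at $y$ is at most $C\delta/\dist(y,\Lambda)$, and the mean value in $a$ of $(\delta/\dist(y,\Lambda))^{n-1}$ is a finite dimensional constant. Since $\varphi(\partial D)$ is negligible, we can choose $a$ so that $\Lambda\cap\varphi(\partial D)=\emptyset$ and the Lipschitz map $\psi:=\Pi\circ\varphi$ satisfies
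$$
|\psi-\varphi|\leq\sqrt n\,\delta,\qquad\int_{\partial D}|\nabla_\tau\psi|^{n-1}\dH\leq C\int_{\partial D}|\nabla_\tau\varphi|^{n-1}\dH.
$$
By \eqref{interpolation}, interpolating between $\varphi$ and $\psi$ in a collar of $\partial D$ costs $O(\delta)$ in Jacobian, and $\|\deg\psi-\deg\varphi\|_{L^1}=O(\delta)$. It is therefore enough to extend $\psi$ to a Lipschitz map $w$ with $\int_D|\det\nabla w|\,dx=\|\deg\psi\|_{L^1}$.

On each $Q_\delta(z)$ the function $\deg\psi$ equals an integer $d_z$, and only finitely many of these are nonzero. In the interior of $D$ choose pairwise disjoint closed cubes, $|d_z|$ of them for each $z$. Let $w$ map each of them affinely onto $\overline{Q_\delta(z)}$, with orientation $\sign d_z$. These cubes contribute exactly $\|\deg\psi\|_{L^1}$.

Let $D'$ be the compact connected oriented manifold obtained by removing their interiors from $D$. We now have a map $\partial D'\to X$ whose degree is zero at every point of $\Lambda$. Hence it sends $[\partial D']$ to zero in $H_{n-1}(X)\cong\bigoplus_{z\in\Lambda}\Z$. The space $X$ is the $(n-1)$-skeleton of a contractible complex, so it is $(n-2)$-connected, and in particular simply connected. The only obstruction to a continuous extension $D'\to X$ thus lies in
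$$
H^n(D',\partial D';\pi_{n-1}(X))\cong\pi_{n-1}(X)\cong H_{n-1}(X),
$$
where the last isomorphism is Hurewicz's, and it is the image of $[\partial D']$ (see \cite[Chapter 4]{Ha}). So the extension exists. We make it Lipschitz by approximating it uniformly with a Lipschitz map having the same boundary values, and composing with $\Pi$. Its Jacobian vanishes a.e., because $|X|=0$.
\end{proof}

\subsection{The distributions $J_u^y$}
Let $u\in W^{1,p}(\Om;\R^n)$. Since $p<n$, Fubini's theorem gives, for every ball $B_R$,
\begin{equation}\label{average}
\int_{B_R}\int_\Om\frac{|\nabla u|^p}{|u-y|^p}\,dx\,dy\leq CR^{n-p}\int_\Om|\nabla u|^p\,dx.
\end{equation}
Hence for a.e. $y$ the map $u_y$ belongs to $W^{1,p}(\Om;\mathbb S^{n-1})$, with $|\nabla u_y|\leq|\nabla u|/|u-y|$. Recalling that $\Det\nabla w:=\frac1n{\rm div}((\adj\nabla w)w)$ for bounded $w\in W^{1,p}$, we have
\begin{equation}\label{field}
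J_u^y={\rm div}\,E_u^y,\qquad E_u^y:=\frac{(\adj\nabla u_y)u_y}{n\omega_n}=\frac{(\adj\nabla u)(u-y)}{n\omega_n|u-y|^n}.
\end{equation}
For a distribution $J$ and an open set $U\subseteq\Om$ we put
$$
J^\pm(U):=\sup\{\pm\langle J,\zeta\rangle:\ \zeta\in C_c^\infty(U),\ 0\leq\zeta\leq1\},\qquad|J|(U):=J^+(U)+J^-(U).
$$
Then $|J|(\Om)<+\infty$ exactly when $J$ is a finite measure, and in that case $J^\pm$ are its positive and negative parts. The supremum can be restricted to a countable family, so $y\mapsto(J_u^y)^\pm(U)$ is measurable. We set
$$
\mathcal N(u):=\int_{\R^n}|J_u^y|(\Om)\,dy.
$$
If $\mathcal N(u)<+\infty$, the measures $\mu_u^\pm$ of Theorem \ref{thm:TV} are well defined, and $\mu_u:=\mu_u^++\mu_u^-$ has mass $\mathcal N(u)$.

If $v\in C^\infty(\overline\Om;\R^n)$ and $y\notin v(\partial\Om)$ is a regular value, Kronecker's formula for the degree gives
\begin{equation}\label{smooth}
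J_v^y=\sum_{x\in v^{-1}(y)}\sign(\det\nabla v(x))\,\delta_x.
\end{equation}
By the area formula, $\mu_v^\pm=(\det\nabla v)^\pm\mathcal L^n$.

\section{Relaxation of the Jacobian: Theorem \ref{thm:TV}}\label{sec:TV}
We prove separately the lower bound (Proposition \ref{prop:lowerTV}), the upper bound (Proposition \ref{prop:upperTV}) and the decomposition \eqref{decomposition} (Proposition \ref{prop:ac}).

\begin{Proposition}[\textbf{Lower bound}]\label{prop:lowerTV}
Let $(v_k)\subset C^\infty(\overline\Om;\R^n)$ converge to $u$ weakly in $W^{1,p}$, and let $U\subseteq\Om$ be open. Then
$$
\int_{\R^n}(J_u^y)^\pm(U)\,dy\leq\liminf_{k\to+\infty}\int_U(\det\nabla v_k)^\pm\,dx.
$$
\end{Proposition}
\begin{proof}
Fix the sign. We may assume that the lower limit is a limit and that $v_k\to u$ a.e. Given $\eta>0$, set
$$
N_k(y):=(J_{v_k}^y)^\pm(U)+\eta\int_\Om|\nabla(v_k)_y|^p\,dx.
$$
For a.e. $y$ such that $\liminf_kN_k(y)<+\infty$, take a subsequence, depending on $y$, which realizes this lower limit. Along it, $(v_k)_y\to u_y$ boundedly a.e. and weakly in $W^{1,p}$. Since $p>n-1$, the matrices $\adj\nabla(v_k)_y$ converge weakly in $L^{p/(n-1)}$ to $\adj\nabla u_y$. By \eqref{field}, $J_{v_k}^y\to J_u^y$ as distributions, and therefore $(J_u^y)^\pm(U)\leq\liminf_kN_k(y)$. Fatou's lemma, \eqref{smooth} and \eqref{average} now give
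$$
\int_{B_R}(J_u^y)^\pm(U)\,dy\leq\lim_{k\to+\infty}\int_U(\det\nabla v_k)^\pm\,dx+C\eta R^{n-p}\sup_k\|\nabla v_k\|_{L^p}^p.
$$
We let first $\eta\to0$ and then $R\to+\infty$.
\end{proof}

For the upper bound we relate $J_u^y$ to the degree of $u$ on small cubes. Fix Borel representatives of $u$ and $\nabla u$, and maps $g_j\in C^\infty(\overline\Om;\R^n)$ with $\sum_j\|g_j-u\|_{W^{1,p}}^p<+\infty$. Let $\Om_h:=\{x:\overline{Q_h(x)}\subset\Om\}$. By Fubini's theorem, for a.e. $x\in\Om_h$,
\begin{equation}\label{regular}
\lim_{j\to+\infty}\int_{\partial Q_h(x)}\big(|g_j-u|^p+|\nabla g_j-\nabla u|^p\big)\dH=0.
\end{equation}
For such $x$ the restriction of $u$ to $\partial Q_h(x)$ is of class $W^{1,p}$, and we denote its degree at $y$ by $d_h(x,y)$. By Lemma \ref{lem:degree}, the degrees of $g_j$ on $\partial Q_h(x)$ converge to $d_h(x,\cdot)$ a.e. and in $L^1(\R^n)$. We also define $e_h(x)\geq0$ by
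$$
e_h(x)^p:=h^{1-n}\int_{\partial Q_h(x)}|\nabla u-\nabla u(x)|^p\dH+h^{-n}\int_{Q_h(x)}|\nabla u(z)-\nabla u(x)|^p\,dz.
$$
The continuity of translations in $L^p$ implies
\begin{equation}\label{e_small}
\lim_{h\to0}\int_{\Om_h}e_h^p\,dx=0.
\end{equation}

\begin{Lemma}[\textbf{Degree on almost every cube}]\label{lem:cubes}
Let $h>0$. For a.e. $y\in\R^n$ we have $J_u^y*\chi_{Q_h(0)}=d_h(\cdot,y)$ in $\Om_h$. In particular, if $\mathcal N(u)<+\infty$, then for a.e. $x\in\Om_h$
\begin{equation}\label{degree_measure}
d_h(x,y)=J_u^y(Q_h(x))\ \text{ for a.e. }y,\qquad\int_{\R^n}d_h^\pm(x,y)\,dy\leq\mu_u^\pm(Q_h(x)).
\end{equation}
\end{Lemma}
\begin{proof}
For $g_j$ in place of $u$ the identity follows from \eqref{smooth}. The map sending $z\in\R^n$ to the function $y\mapsto(z-y)/|z-y|^n$ is bounded and continuous with values in $L^1(B_R)$, and $\adj\nabla g_j\to\adj\nabla u$ in $L^1$. Hence $E_{g_j}^y(x)\to E_u^y(x)$ in $L^1(\Om\times B_R)$ for every $R$. The operator $E\mapsto({\rm div}\,E)*\chi_{Q_h(0)}$ is bounded from $L^1(\Om)$ to $L^1(\Om_h)$, because $\nabla\chi_{Q_h(0)}$ is a finite measure. So the left-hand sides converge in $L^1(\Om_h\times B_R)$, while the right-hand sides converge a.e.
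\end{proof}

\begin{Lemma}[\textbf{Two extensions}]\label{lem:extensions}
Let $Q$ be a cube of side $h$, and let $\varphi:\partial Q\to\R^n$ be a Lipschitz map satisfying \eqref{excess}.
\begin{itemize}
\item[\rm(i)] There is a Lipschitz extension $v$ of $\varphi$ such that
$$
\int_Q|\nabla v-A|^p\,dx\leq Ch^ne^p,\qquad\int_Q|\det\nabla v|\,dx\leq\|\deg\varphi\|_{L^1}+Ch^ne\,(|A|+e)^{n-1}.
$$
\item[\rm(ii)] For every $\eta>0$ there is a Lipschitz extension $v$ of $\varphi$ such that
$$
\int_Q|\nabla v-A|^p\,dx\leq Ch^n(|A|+e)^p+\eta,\qquad\int_Q|\det\nabla v|\,dx\leq\|\deg\varphi\|_{L^1}+\eta.
$$
\end{itemize}
\end{Lemma}
\begin{proof}
Assume that $Q$ is centred at the origin.

(i) Let $L$ be as in \eqref{Morrey}, put $\rho:=\varphi-L$ on $\partial Q$, and define $v(t\theta):=L(t\theta)+t\rho(\theta)$ for $0\leq t\leq1$. Let $\tau_1,\dots,\tau_{n-1}$ be the coordinate vectors tangent to $\partial Q$ at $\theta$. The basis $(\theta/h,\tau_1,\dots,\tau_{n-1})$ is bounded and has determinant $\pm1/2$. The matrix $\nabla v(t\theta)-A$ sends $\theta/h$ to $\rho(\theta)/h$, which has norm at most $Ce$, and sends $\tau_i$ to $\partial_{\tau_i}\rho(\theta)$. With $g:=|\nabla_\tau\rho(\theta)|$, it follows that
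$$
|\nabla v-A|\leq C(e+g),\qquad|\det\nabla v-\det A|\leq Ce(|A|+g)^{n-1}+C|A|\,g\,(|A|+g)^{n-2}.
$$
The mean value of $g^p$ over $Q$ is at most $e^p$. We conclude by H\"older's inequality and \eqref{almost_affine}.

(ii) Let $w$ be given by Lemma \ref{lem:filling}, with $\eta/2$ in place of $\eta$. For $s\in(0,1)$ set $v(x):=w(x/s)$ in $sQ$, and $v(t\theta):=\varphi(\theta)$ for $s\leq t\leq1$. The Jacobian of $v$ vanishes outside $sQ$, so $\int_Q|\det\nabla v|\,dx=\int_Q|\det\nabla w|\,dx$. Since $p<n$,
$$
\int_Q|\nabla v|^p\,dx\leq Ch\int_{\partial Q}|\nabla_\tau\varphi|^p\dH+s^{n-p}\int_Q|\nabla w|^p\,dx,
$$
and it suffices to take $s$ small.
\end{proof}

\begin{Proposition}[\textbf{Upper bound}]\label{prop:upperTV}
If $\mathcal N(u)<+\infty$, there is a sequence $(v_k)\subset C^\infty(\overline\Om;\R^n)$ converging to $u$ strongly in $W^{1,p}$ such that
\begin{equation}\label{recovery}
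\lim_{k\to+\infty}\int_\Om(\det\nabla v_k)^\pm\,dx=\mu_u^\pm(\Om).
\end{equation}
\end{Proposition}
\begin{proof}
Fix an open set $\Om'\subset\subset\Om$ and $\eps>0$. For $M\geq1$ define on $\Om_h$
$$
F_h:=e_h^p+M^{n-1}e_h+(|\nabla u|+e_h)^p\,\chi_{\{|\nabla u|+e_h>M\}}.
$$
The last term is at most $2^pe_h^p+2^p|\nabla u|^p\chi_{\{|\nabla u|>M/2\}}$. By \eqref{e_small} we can choose first $M$ and then $h\leq1$ so that $\int_{\Om_h}F_h\,dx<\eps$, and so that every closed cube of side $h$ meeting $\overline{\Om'}$ lies in $\Om$.

Averaging over $z\in Q_h(0)$, we find a lattice $z+h\Z^n$ whose points $x_1,\dots,x_m$ in $\Om_h$ all satisfy \eqref{regular} and \eqref{degree_measure}, and such that
\begin{equation}\label{lattice}
\sum_{i=1}^mh^nF_h(x_i)<\eps.
\end{equation}
Put $Q_i:=Q_h(x_i)$. The set $D:=\bigcup_i\overline{Q_i}$ is a neighbourhood of $\overline{\Om'}$.

We apply Lemma \ref{lem:extensions} in $Q_i$, with $\varphi$ the restriction of $g_j$ and $A=\nabla u(x_i)$. By \eqref{regular} and \eqref{degree_measure}, as $j\to+\infty$ we may take $e=e_h(x_i)+o(1)$, and $\|\deg\varphi\|_{L^1}\leq\mu_u(Q_i)+o(1)$. We use (i) if $|\nabla u(x_i)|+e_h(x_i)\leq M$, and (ii) with $\eta=\eps/m$ otherwise. All the extensions agree with $g_j$ on the faces, so they define a Lipschitz map $v$ on $D$. For $j$ large, \eqref{lattice} and the definition of $e_h$ give
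$$
\int_D|\nabla v-\nabla u|^p\,dx\leq C\eps,\qquad\int_D|\det\nabla v|\,dx\leq\sum_{i=1}^m\mu_u(Q_i)+C\eps\leq\mathcal N(u)+C\eps.
$$
Poincar\'e's inequality for $v-g_j$ in each $Q_i$ gives also $\int_D|v-u|^p\,dx\leq C\eps$ for $j$ large.

We now take $\Om'=\Phi_k(\Om)$ as in Remark \ref{rem:class} and $\eps=1/k$, and let $v_k$ be a sufficiently fine mollification of $v\circ\Phi_k$. Then $v_k\to u$ in $W^{1,p}(\Om;\R^n)$, and by a change of variables $\limsup_k\int_\Om|\det\nabla v_k|\,dx\leq\mu_u^+(\Om)+\mu_u^-(\Om)$. Together with Proposition \ref{prop:lowerTV}, this implies \eqref{recovery}.
\end{proof}

\begin{Proposition}[\textbf{Absolutely continuous part}]\label{prop:ac}
If $\mathcal N(u)<+\infty$, the density of $\mu_u^\pm$ with respect to $\mathcal L^n$ is $(\det\nabla u)^\pm$.
\end{Proposition}
\begin{proof}
Fix the sign, let $h\to0$ along a sequence, and define on $\Om_h$
$$
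a_h(x):=h^{-n}\int_{\R^n}d_h^\pm(x,y)\,dy,\qquad b_h(x):=h^{-n}\mu_u^\pm(Q_h(x)).
$$
Then $a_h\leq b_h$ by \eqref{degree_measure}, and $\int_{\Om_h}b_h\,dx\leq\mu_u^\pm(\Om)$. By Lemma \ref{lem:cubes}, for a.e. $y$ we have $h^{-n}d_h(\cdot,y)\to J_u^y$ as distributions, whence
$$
(J_u^y)^\pm(\Om)\leq\liminf_{h\to0}h^{-n}\int_{\Om_h}d_h^\pm(x,y)\,dx.
$$
Fatou's lemma gives $\mu_u^\pm(\Om)\leq\liminf_h\int_{\Om_h}a_h\,dx$. Therefore $\|b_h-a_h\|_{L^1(\Om_h)}\to0$.

Now $b_h$ converges a.e. to the density of $\mu_u^\pm$. On the other hand, \eqref{almost_affine} gives $|a_h-(\det\nabla u)^\pm|\leq Ce_h(|\nabla u|+e_h)^{n-1}$, and by \eqref{e_small} the right-hand side tends to zero locally in measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:TV}]
Propositions \ref{prop:lowerTV} and \ref{prop:upperTV} give $\mathcal N(u)\leq TV(u;\Om)\leq TV^s(u;\Om)\leq\mathcal N(u)$, and \eqref{decomposition} is Proposition \ref{prop:ac}.
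\end{proof}

\begin{Remark}[\textbf{Comparison with the distributional determinant}]\label{rem:Det}
Let $u$ be bounded and $R>\|u\|_{L^\infty}$. By Lemma \ref{lem:cubes}, $J_u^y=0$ for a.e. $y\notin B_R(0)$. Integrating \eqref{field} over $B_R(0)$ gives the weak coarea formula $\Det\nabla u=\int_{\R^n}J_u^y\,dy$ of \cite{JS}. If $TV(u;\Om)$ is finite, we get $\Det\nabla u=\mu_u^+-\mu_u^-$. Hence $TV(u;\Om)=|\Det\nabla u|(\Om)$ if and only if $\sigma_u^+\perp\sigma_u^-$.
\end{Remark}

\section{Relaxation of polyconvex energies: Theorem \ref{thm:poly}}\label{sec:poly}
We first describe the behaviour at infinity of the integrands. Given $\ell_\pm$, we write $\ell(s):=\ell_+s^++\ell_-s^-$ for $s\in\R$.

\begin{Lemma}[\textbf{Quasiconvex integrands at infinity}]\label{lem:qc}
Let $V$ be quasiconvex, with $0\leq V(\xi)\leq C(1+|\xi|^p+|\det\xi|)$. There are $\ell_\pm\geq0$ such that for every $\eps>0$ there is $C_\eps$ with
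\begin{equation}\label{structure}
|V(\xi)-\ell(\det\xi)|\leq\eps|\det\xi|+C_\eps(1+|\xi|^p)\qquad\forall\xi\in\R^{n\times n}.
\end{equation}
\end{Lemma}
\begin{proof}
The case $\det\xi=0$ is trivial, and the case $\det\xi<0$ reduces to $\det\xi>0$ by composing $V$ with a reflection.

{\it Step 1: definition of $\ell_+$.} For $T>t>0$ we test quasiconvexity in the unit ball with the map equal to $Tx$ for $|x|\leq t/T$ and to $tx/|x|$ otherwise. This gives
$$
V(t\,\Id)\leq(t/T)^nV(T\,\Id)+C(1+t^p).
$$
Dividing by $t^n$, and letting first $T\to+\infty$ and then $t\to+\infty$, we see that the finite limit $\ell_+:=\lim_{t\to+\infty}t^{-n}V(t\,\Id)$ exists.

{\it Step 2: a chain of rank-one segments.} Let $\det\xi=t^n$ with $t>0$, and note that $t\leq|\xi|$. By a \emph{move} we mean the addition of a matrix of rank at most one which leaves the determinant unchanged. We claim that $\xi$ can be joined to $t\,\Id$ by at most $C$ moves, through matrices of norm at most $C|\xi|$.

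Adding to a row a multiple of another one, with coefficient in $[-1,1]$, is a move which at most doubles the norm. Three such moves exchange two rows up to a sign, and the same holds for columns. Gaussian elimination with complete pivoting thus joins $\xi$ to a diagonal matrix with entries bounded by $R:=C|\xi|\geq t$. If this matrix is not $t\,\Id$, it has two diagonal entries $a,b$ different from $t$, and we can take $|a|\leq t$. On the corresponding block we perform the four moves
$$
\begin{pmatrix}a&0\\0&b\end{pmatrix}\to
\begin{pmatrix}a&R\\0&b\end{pmatrix}\to
\begin{pmatrix}t&R\\ \frac{(t-a)b}R&b\end{pmatrix}\to
\begin{pmatrix}t&R\\0&\frac{ab}t\end{pmatrix}\to
\begin{pmatrix}t&0\\0&\frac{ab}t\end{pmatrix}.
$$
All entries are bounded by $2R$, and $|ab/t|\leq R$. Repeating this at most $n-1$ times proves the claim.

{\it Step 3: conclusion.} Put $\rho:=t^{n/p}$. Suppose that $t\geq1$ and $|\xi|\leq\kappa\rho$, with $\kappa$ so small that the chain lies in $\{|\cdot|\leq\rho/2\}$. On the line through two consecutive matrices the determinant is affine, hence constantly equal to $t^n$. On this line $V$ is convex, and $0\leq V\leq Ct^n$ at the points of norm at most $\rho$. So the slope of $V$ along the chain is at most $Ct^n/\rho$, and
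$$
|V(\xi)-V(t\,\Id)|\leq C\kappa t^n.
$$
We can therefore choose $\kappa$ and $t_0$, depending on $\eps$, so that $|V(\xi)-\ell_+t^n|\leq\eps t^n$ whenever $|\xi|\leq\kappa\rho$ and $t\geq t_0$. In the remaining cases $\det\xi\leq\kappa^{-p}|\xi|^p+t_0^n$, and \eqref{structure} follows from the growth assumption.
\end{proof}

For polyconvex integrands the exponent $p$ in the lower estimate can be improved.

\begin{Lemma}[\textbf{Polyconvex integrands at infinity}]\label{lem:pc}
If in Lemma \ref{lem:qc} the function $V$ is polyconvex, then for every $\eps>0$ there is $C_\eps$ with
$$
V(\xi)\geq\ell(\det\xi)-\eps|\det\xi|-C_\eps(1+|\xi|^{n-1})\qquad\forall\xi\in\R^{n\times n}.
$$
\end{Lemma}
\begin{proof}
Again it suffices to consider $\det\xi\geq0$. Fix $t>0$. By polyconvexity there are $\alpha_t\in\R$ and an affine function $\Gamma_t$ of the minors of order at most $n-1$ such that $V\geq\alpha_t\det+\Gamma_t$, with equality at $t\,\Id$.

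Let $Z$ be the set of those $z\in\{0,1\}^n$ for which $z_1+\dots+z_n$ has the parity of $n-1$. The matrices $\xi_z:=2t\diag(z)$, $z\in Z$, are singular, so $\Gamma_t(\xi_z)\leq V(\xi_z)\leq C(1+t^p)$. If $z$ is uniformly distributed in $Z$, any $n-1$ of its coordinates are independent and have mean $1/2$. Hence $\Gamma_t(t\,\Id)$ is the mean of the numbers $\Gamma_t(\xi_z)$, and
$$
\alpha_tt^n=V(t\,\Id)-\Gamma_t(t\,\Id)\geq V(t\,\Id)-C(1+t^p).
$$
For $t$ large we get $\alpha_t\geq\ell_+-\eps$, and $V\geq\alpha_t\det+\Gamma_t$ gives the assertion.
\end{proof}

From now on $W$ satisfies \eqref{growth}, and $\ell_\pm$ are the constants of Lemma \ref{lem:qc} for $V=\Wq$. Then \eqref{recession} follows from \eqref{structure}, and $\ell_\pm\geq c$ by \eqref{growth}.

The following setting serves for the lower bounds of this section and the next. Let $(v_k)\subset C^\infty(\overline\Om;\R^n)$ converge to $u$ weakly in $W^{1,p}$, with $\liminf_k\F(v_k;\Om)<+\infty$. By \eqref{growth} and Proposition \ref{prop:lowerTV}, $\mathcal N(u)<+\infty$. After passing to a subsequence which realizes the lower limit, we may assume that
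\begin{equation}\label{lambda}
W(\nabla v_k)\mathcal L^n\stackrel*\wto\lambda\quad\text{in }\Om,\qquad\lambda(\Om)\leq\lim_{k\to+\infty}\F(v_k;\Om).
\end{equation}
Theorem \ref{thm:FM} gives $\lambda(\overline B)\geq\int_B\Wq(\nabla u)\,dx$ for every ball $B\subset\subset\Om$. Denoting by $\lambda^s$ the singular part of $\lambda$, we deduce
\begin{equation}\label{bulk}
\lim_{k\to+\infty}\F(v_k;\Om)\geq\int_\Om\Wq(\nabla u)\,dx+\lambda^s(\Om).
\end{equation}

\begin{Proposition}[\textbf{Lower bound}]\label{prop:lowerF}
If $W=P+f$ as in Theorem \ref{thm:poly}, then $\lambda^s\geq\ell_+\sigma_u^++\ell_-\sigma_u^-$.
\end{Proposition}
\begin{proof}
Since $P\leq\Wq\leq P+C(1+|\xi|^p)$, the functions $P$ and $\Wq$ have the same constants $\ell_\pm$. We apply Lemma \ref{lem:pc} to $P$, and absorb the error terms using $n-1<p$ and the first inequality in \eqref{growth}. For every $\eps>0$ this yields
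$$
\ell(\det\xi)\leq(1+\eps)W(\xi)+C_\eps.
$$
By Proposition \ref{prop:lowerTV}, for every open set $U\subset\subset\Om$,
$$
\ell_+\mu_u^+(U)+\ell_-\mu_u^-(U)\leq(1+\eps)\lambda(\overline U)+C_\eps|U|.
$$
Let $K\subset\Om$ be compact with $|K|=0$. Shrinking $U$ to $K$ and then letting $\eps\to0$, we obtain $\ell_+\sigma_u^+(K)+\ell_-\sigma_u^-(K)\leq\lambda^s(K)$. The assertion follows by inner regularity.
\end{proof}

\begin{Proposition}[\textbf{Upper bound}]\label{prop:upperF}
If $\mathcal N(u)<+\infty$, then $\Fb(u;\Om)$ is at most the right-hand side of \eqref{representation}, which is finite.
\end{Proposition}
\begin{proof}
Finiteness follows from \eqref{growth} and \eqref{decomposition}. Let $(v_k)$ be the sequence of Proposition \ref{prop:upperTV}; we may assume that $\nabla v_k\to\nabla u$ a.e. By \eqref{structure} the function
$$
\ell(\det\xi)+\eps|\det\xi|+C_\eps(1+|\xi|^p)-\Wq(\xi)
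$$
is nonnegative. We evaluate it at $\nabla v_k$ and apply Fatou's lemma. Using the strong convergence, \eqref{recovery} and \eqref{decomposition}, we find
$$
\limsup_{k\to+\infty}\int_\Om\Wq(\nabla v_k)\,dx\leq\int_\Om\Wq(\nabla u)\,dx+(\ell_++\eps)\sigma_u^+(\Om)+(\ell_-+\eps)\sigma_u^-(\Om),
$$
and $\eps$ is arbitrary. By \eqref{Dacorogna} there are Lipschitz maps $w_k$ with $|w_k-v_k|\leq1/k$ and $\F(w_k;\Om)\leq\int_\Om\Wq(\nabla v_k)\,dx+1/k$. They are bounded in $W^{1,p}$ by \eqref{growth}, hence converge weakly to $u$.
\end{proof}

We saw before \eqref{lambda} that $\Fb(u;\Om)<+\infty$ implies $\mathcal N(u)<+\infty$. Theorem \ref{thm:poly} therefore follows from \eqref{bulk} and Propositions \ref{prop:lowerF} and \ref{prop:upperF}.

\section{General integrands and simple cavities: Theorem \ref{thm:simple}}\label{sec:simple}
Lemma \ref{lem:pc} is not available for a general $W$. Instead we complete $v_k$, near a cavity, to a map with affine boundary values, and use quasiconvexity. In view of \eqref{bulk} and Proposition \ref{prop:upperF}, Theorem \ref{thm:simple} is a consequence of the following estimate.

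\begin{Proposition}[\textbf{Lower bound at a simple cavity}]\label{prop:atom}
Let $(v_k)$ and $\lambda$ be as in \eqref{lambda}. Let $x_0\in\Om$ and $\cav\subset\R^n$ be such that $J_u^y(\{x_0\})=\chi_\cav(y)$ for a.e. $y$. Then $\lambda(\{x_0\})\geq\ell_+|\cav|$.
\end{Proposition}
\begin{proof}
Note that $|\cav|\leq\mathcal N(u)<+\infty$. Assume $x_0=0$ and, passing to a subsequence, $\sum_k\|v_k-u\|_{L^p}^p<+\infty$. Fix $\eps>0$.

{\it Step 1: choice of a cube.} Fix $h$ so small that every cube $Q=Q_h(x)$ with $|x|_\infty<h/4$ satisfies $\overline Q\subset\Om$ and
\begin{equation}\label{punctured}
|Q|+(\lambda+\mu_u)(\overline Q\setminus\{0\})<\eps.
\end{equation}
By Fubini's theorem and Fatou's lemma, for a.e. such $x$ we have $v_k\to u$ in $L^p(\partial Q)$ and $\liminf_k\|v_k\|_{W^{1,p}(\partial Q)}<+\infty$. Choose one which also satisfies \eqref{regular} and \eqref{degree_measure}. Along a further subsequence, $(v_k)$ is bounded in $W^{1,p}(\partial Q)$ and converges to $u$ uniformly on $\partial Q$. By \eqref{degree_measure} and \eqref{punctured}, $\|d_h(x,\cdot)-\chi_\cav\|_{L^1}<\eps$.

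{\it Step 2: extension to an affine map.} Let $\varphi$ be the restriction of $g_j$ to $\partial Q$, and let $H_k$ be the interpolation between $v_k$ and $\varphi$ on $\overline{2Q}\setminus Q$. By Lemma \ref{lem:degree} and \eqref{interpolation}, we can fix $j$ so that
$$
\|\deg\varphi-\chi_\cav\|_{L^1}<2\eps,\qquad\int_{2Q\setminus Q}|\det\nabla H_k|\,dx<\eps\quad\text{for all large }k.
$$
Choose $T$ with $|\cav\setminus3TQ|<\eps$. On the shell $\overline{3Q}\setminus2Q$ we prescribe $\varphi(x/2)$ on the inner boundary and $Tx$ on the outer one. The degree of this datum is $\chi_{3TQ}-\deg\varphi$, which differs from $\chi_{3TQ\setminus\cav}$ by less than $3\eps$ in $L^1$. We fill it by Lemma \ref{lem:filling} with $\eta=\eps$, and join the result to $H_k$. We obtain Lipschitz maps $w_k$ on $D:=\overline{3Q}\setminus Q$, equal to $v_k$ on $\partial Q$ and to $Tx$ on $\partial(3Q)$, such that for large $k$
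\begin{equation}\label{outer}
\int_D\ell(\det\nabla w_k)\,dx\leq\ell_+\big(|3TQ|-|\cav|\big)+C\eps,\qquad
\int_D\big(1+|\nabla w_k|^p+|\det\nabla w_k|\big)\,dx\leq K.
\end{equation}
Here $K$ may be large, but it does not depend on $k$.

{\it Step 3: compression.} To make $K$ harmless we shrink $D$, without changing $v_k$ near the origin. For $s\in(0,1)$ define the bi-Lipschitz map $\Theta:sQ\to Q$ by
$$
\Theta(t\theta):=t\theta\quad\text{if }t\leq s^2,\qquad\Theta(t\theta):=(t/s)^2\theta\quad\text{if }s^2\leq t\leq s.
$$
In the second region $|\nabla\Theta|\leq Ct/s^2$ and $\det\nabla\Theta=2(t/s^2)^n$. Since $t/s^2\geq1$ and $p<n$, we have there $1+|\nabla\Theta|^p\leq C\det\nabla\Theta$. A change of variables and \eqref{growth} give
$$
\int_{sQ\setminus s^2Q}\Wq(\nabla(v_k\circ\Theta))\,dx\leq C\int_{Q\setminus s^2Q}(1+W(\nabla v_k))\,dx.
$$
Hence, by \eqref{lambda} and \eqref{punctured},
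\begin{equation}\label{inner}
\limsup_{k\to+\infty}\int_{sQ}\Wq(\nabla(v_k\circ\Theta))\,dx\leq\lambda(\{0\})+C\eps.
\end{equation}

{\it Step 4: conclusion.} The map equal to $v_k\circ\Theta$ in $sQ$ and to $w_k(x/s)$ in $sD$ is Lipschitz on $3sQ$, and has boundary values $Tx/s$. We use it to test the quasiconvexity of $\Wq$. In $sQ$ we apply \eqref{inner}. In $sD$ we apply \eqref{structure}, with a parameter $\eta$ in place of $\eps$, together with \eqref{outer}. The result is
$$
|3sQ|\,\Wq\Big(\frac Ts\,\Id\Big)\leq\lambda(\{0\})+\ell_+\big(|3TQ|-|\cav|\big)+C\eps+\eta K+C_\eta s^{n-p}K.
$$
By \eqref{recession} the left-hand side tends to $\ell_+|3TQ|$ as $s\to0$. Letting then $\eta\to0$, we get $\ell_+|\cav|\leq\lambda(\{0\})+C\eps$, and $\eps$ is arbitrary.
\end{proof}

\begin{Remark}[\textbf{Invertible deformations}]\label{rem:MS}
Let $u$ be bounded. Suppose that its degree on almost every sphere takes only the values $0$ and $1$, and that $\Det\nabla u$ is a finite measure with purely atomic singular part. These properties hold for the bounded admissible deformations of M\"uller and Spector \cite{MS}. Lemma \ref{lem:cubes} is valid for balls, with the same proof, and shows that $J_u^y\geq0$ for a.e. $y$. By Remark \ref{rem:Det}, $\mu_u^-=0$ and $\mu_u^+=\Det\nabla u$. Taking balls which shrink to an atom $x$, we get $J_u^y(\{x\})\in\{0,1\}$ for a.e. $y$. Thus $u$ has simple cavities.
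\end{Remark}

\section{A quasiconvex counterexample: Theorem \ref{thm:example}}\label{sec:example}
Let $n=3$ and $2<p<3$. We construct a map which opens a positive and a negative cavity at the same point, and we fill both of them in one thin tube. In the tube $|\nabla v|^p$ and $|\det\nabla v|$ have the same order, and on such matrices a quasiconvex integrand can lie below its recession function.

\begin{proof}[Proof of Theorem \ref{thm:example}]
{\it Step 1: the integrand.} As in \cite{Sv}, we obtain a quasiconvex function from a singular integral estimate. Write $\zeta\in\R^{2\times2}$ as the sum of its conformal part $\zeta_c$ and its anticonformal part $\zeta_a$. Since the Beurling transform is bounded in $L^p$, there is $K_p$ such that $\int|(\nabla\phi)_c|^p\leq K_p\int|(\nabla\phi)_a|^p$ for all compactly supported Lipschitz maps $\phi:\R^2\to\R^2$. Let $G$ be the quasiconvex envelope of $K_p|\zeta_a|^p-|\zeta_c|^p$. Then $G(0)=0$, so $G$ is finite and quasiconvex. It is positively $p$-homogeneous, whence $|G(\zeta)|\leq C|\zeta|^p$, and $G(\pm\Id)\leq-|\Id|^p\leq-1$.

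Let $\mathcal R:=\diag(-1,1)$, and denote by $\widehat\xi$ the upper left $2\times2$ block of $\xi\in\R^{3\times3}$. For $\delta\in(0,1)$ set
$$
W(\xi):=\max\big\{0,\ \det\xi+G(\widehat\xi),\ -\det\xi+G(\mathcal R\widehat\xi)\big\}+\delta\,(|\xi|^p+|\det\xi|).
$$
The functions $G(\widehat\xi)$ and $G(\mathcal R\widehat\xi)$ are quasiconvex by Fubini's theorem. Hence $W$ is quasiconvex. It satisfies \eqref{growth}, and $\ell_+=\ell_-=1+\delta$.

{\it Step 2: the map.} For $\gamma>0$ and $\zeta\in\R^{2\times2}$ put
$$
m(\zeta):=\max\big\{0,\ \gamma\det\zeta+G(\zeta),\ -\gamma\det\zeta+G(\mathcal R\zeta)\big\}.
$$
If $\zeta$ is one of the four matrices $\diag(\pm1,\pm1)$, then either $\det\zeta=1$ and $\zeta=\pm\Id$, or $\det\zeta=-1$ and $\mathcal R\zeta=\pm\Id$. We can thus fix $\gamma$ so large that $m(\zeta)\leq\gamma|\det\zeta|-1$ at these four matrices.

Let $S:=(-1,1)^2$. The gradient of $N^{-1}(\dist(Nx_1,\Z),\dist(Nx_2,\Z))$ takes only these four values. We cut this map off in a layer of width $1/N$ along $\partial S$, which keeps the gradient bounded independently of $N$. Taking $N$ large and mollifying, we find $w\in C_c^\infty(S;\R^2)$ with $\int_Sm(\nabla w)\,dx'<\gamma\int_S|\det\nabla w|\,dx'$. Hence there is $\beta\in C_c^\infty(S)$ with $|\beta|\leq1$ and
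\begin{equation}\label{gain}
\frac1\gamma\int_Sm(\nabla w)\,dx'<\int_S\beta\det\nabla w\,dx'.
\end{equation}
None of $\gamma,w,\beta$ depends on $\delta$. For $x=(x',x_3)\in\R^3$ define
$$
U(x):=\big(w(x'),\,\beta(x')+x_3\big),\qquad u(x):=U\Big(\frac x{|x|_\infty}\Big).
$$
Then $u\in W^{1,p}(\Om;\R^3)$. Let $\varphi$ be the restriction of $U$ to $\partial\Om$. For $y\notin\varphi(\partial\Om)$, the degree of $u$ on the boundary of a cube is $\deg\varphi(y)$ if the cube contains the origin, and is zero if its closure does not. By Lemma \ref{lem:cubes}, $J_u^y=\deg\varphi(y)\,\delta_0$ for a.e. $y$. We apply \eqref{area} with $b(y)=\sign y_3$. Since $\det\nabla U=\det\nabla w$ and $\int_{-1}^1\sign(\beta+x_3)\,dx_3=2\beta$, we obtain
\begin{equation}\label{volume}
\ell_+\sigma_u^+(\Om)+\ell_-\sigma_u^-(\Om)=(1+\delta)\|\deg\varphi\|_{L^1}\geq2\int_S\beta\det\nabla w\,dx'.
\end{equation}

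{\it Step 3: the approximating maps.} For $r>0$ let $L:=r^{p-2}/\gamma$. Since $2<p<3$, we have $r<L$ for small $r$, and $L\to0$ as $r\to0$. Set
$$
\rho(x):=r+(|x_3|-L)^+,\qquad v_r(x):=U\Big(\frac{x'}{\rho(x)},\ \frac{x_3}{\max\{L,|x|_\infty\}}\Big),
$$
and let $T_r:=\{|x'|_\infty<r,\ |x_3|<L\}$ be the tube. The maps $v_r$ are Lipschitz and uniformly bounded. As $r\to0$ they converge a.e., together with their gradients, to $U(x'/|x_3|,x_3/|x|_\infty)$. This map equals $u$, because $w$ and $\beta$ vanish outside $S$.

Outside $T_r$ there are two regions. Where $|x'|_\infty\geq\rho(x)$, the first two components of $v_r$ vanish and $|\nabla v_r|\leq C/|x|$. Where $|x'|_\infty<\rho(x)$ and $|x_3|\geq L$, we have $|x'|_\infty<|x_3|$, so the last argument of $U$ is $\pm1$; there $v_r$ is locally a function of $x'/\rho(x)$ alone, and $|\nabla v_r|\leq C/\rho(x)$. Thus, in $\Om\setminus T_r$, the Jacobian of $v_r$ vanishes and $\nabla v_r$ is bounded in $L^q$ for every $q<3$. By \eqref{growth} and Vitali's theorem,
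\begin{equation}\label{outside}
\lim_{r\to0}\int_{\Om\setminus T_r}W(\nabla v_r)\,dx=\int_\Om W(\nabla u)\,dx.
\end{equation}

In $T_r$ we have $v_r(x)=U(x'/r,x_3/L)$, so that
$$
\widehat{\nabla v_r}=r^{-1}\nabla w(x'/r),\qquad\det\nabla v_r=\gamma r^{-p}\det\nabla w(x'/r),\qquad|\nabla v_r|\leq C/r.
$$
Using the homogeneity of $G$ and the identity $2Lr^2=2r^p/\gamma$, we get
\begin{equation}\label{tube}
\int_{T_r}W(\nabla v_r)\,dx\leq\frac2\gamma\int_Sm(\nabla w)\,dx'+C_0\,\delta,
\end{equation}
with $C_0$ independent of $r$ and $\delta$. By \eqref{outside}, \eqref{tube} and \eqref{growth}, the maps $v_r$ are bounded in $W^{1,p}$, hence converge weakly to $u$. By \eqref{gain} we can choose $\delta$ so small that the right-hand side of \eqref{tube} is strictly less than $2\int_S\beta\det\nabla w\,dx'$. The assertion follows from \eqref{volume}, \eqref{outside} and \eqref{tube}.
\end{proof}

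\begin{Remark}[\textbf{Relaxation in the strong convergence}]
Let $W$ be quasiconvex and satisfy \eqref{growth}. If $v_k\to u$ strongly in $W^{1,p}$, we can apply Fatou's lemma to the nonnegative function $W(\xi)-\ell(\det\xi)+\eps|\det\xi|+C_\eps(1+|\xi|^p)$. With Proposition \ref{prop:lowerTV}, this shows that $\liminf_k\F(v_k;\Om)$ is at least the right-hand side of \eqref{representation}. The sequence $(v_k)$ in the proof of Proposition \ref{prop:upperF} converges strongly and attains this value. So the right-hand side of \eqref{representation} is always the relaxation of $\F$ in the strong convergence. By Theorems \ref{thm:poly} and \ref{thm:example}, the weak and the strong relaxation coincide for polyconvex integrands, but not for all quasiconvex ones.
\end{Remark}

\end{document}
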